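# Threshold dynamics and finite-time blow-up for NLS with an inverse-square potential: all intercritical powers and arbitrary $H^1$ data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all $H^1$ solutions of the focusing NLS with an attractive inverse-square potential that have the mass and energy of the ground state. The result holds in every dimension $d\ge3$, for every intercritical power and every coupling above the Hardy constant. It requires neither radial symmetry nor finite variance. The main tool is a multiscale virial weight that depends monotonically on the mass density. Without potential, it also proves the Holmer–Roudenko finite-time blow-up conjecture in the remaining intercritical range $1/2<s_c<1$.

## 1. Introduction

We study
$$i u_t=\mathcal Lu-|u|^pu,\qquad \mathcal L=-\Delta+a|x|^{-2},\qquad u(0)\in H^1(\mathbb R^d),\tag{1.1}$$
where
$$d\ge3,\qquad \tfrac4d<p<\tfrac4{d-2},\qquad -\tfrac{(d-2)^2}4<a\le0.\tag{1.2}$$
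Put $r=p+2$, $2^*=\frac{2d}{d-2}$, $s_c=\frac d2-\frac2p\in(0,1)$, and
$$M(f)=\|f\|_2^2,\quad K(f)=\langle\mathcal Lf,f\rangle,\quad N(f)=\|f\|_r^r,\quad E=\tfrac12K-\tfrac1rN.$$
By Hardy's inequality, $K(f)\sim\|\nabla f\|_2^2$. Let $Q$ be the positive radial $H^1$ solution of $\mathcal LQ+Q=Q^{p+1}$, and let
$$\Sigma=\{f\in H^1:M(f)=M(Q),\ E(f)=E(Q)\}.$$
A solution *scatters* forward if $e^{it\mathcal L}u(t)$ converges in $H^1$ as $t\to+\infty$.

### Previous results

For $a<0$, Yang, Zeng and Zhang [YZZ, Theorem 1.2] classified solutions in $\Sigma$ under the conditions
$$d\in\{3,4,5\},\qquad p\ge1,\qquad a>-\tfrac{(d-2)^2}{4}\Big(1-\tfrac{p^2}{(p+1)^2}\Big).$$
When $K(u(0))>K(Q)$, they also assume radial symmetry or finite variance.

Below the threshold, scattering is known for the 3D cubic equation [KMVZ], for $3\le d\le6$ in a restricted range of $a$ [LMM], and for radial data in higher dimensions [Z]. The finite-time blow-up results in [KMVZ, LMM] need symmetry or finite variance. See [BCMS] for the radial threshold problem with a repulsive potential.

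For $a=0$, the threshold classification is due to [DR, CFR], following [DM]. For general data with $K(u(0))>K(Q)$, it is known that threshold solutions other than the special one blow up or grow up [GI]. Holmer and Roudenko [HR] conjectured that below the threshold all such data blow up in finite time. B. Yang [Y] recently proved this for the 3D cubic equation, and Liu and Yang [LY] for $0<s_c\le\frac12$. Their key estimate fails for $s_c>\frac12$ [LY, Remark 3.3].

### New results

*Symmetries* means phase rotations, time translations and $u(t)\mapsto\bar u(-t)$.

**Theorem 1.** *Assume (1.2) and $a<0$. There are solutions $U_\pm$ in $\Sigma$ such that*
$$\|U_\pm(t)-e^{it}Q\|_{H^1}\le Ce^{-ct}\quad(t\ge0),\qquad \pm\big(K(U_\pm)-K(Q)\big)>0.$$
*The solution $U_-$ is global and scatters backward, and $U_+$ blows up in finite negative time. Let $u$ be any solution with $u(0)\in\Sigma$.*

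1. *If $K(u(0))<K(Q)$, then $u$ scatters in both time directions or equals $U_-$ up to symmetries.*
2. *If $K(u(0))=K(Q)$, then $u=e^{i(t+\theta)}Q$.*
3. *If $K(u(0))>K(Q)$, then $u$ blows up in finite time in both directions or equals $U_+$ up to symmetries.*

**Theorem 2.** *Assume (1.2), $M(u)=M(Q)$ and $E(u)<E(Q)$.*

1. *If $K(u(0))<K(Q)$, then $u$ scatters in both time directions.*
2. *If $K(u(0))>K(Q)$, then $u$ blows up in finite time in both directions.*

The normalization $M(u)=M(Q)$ can always be achieved by scaling. In particular, every $H^1$ solution with negative energy blows up in finite time.

Theorem 1 removes all four restrictions of [YZZ] and determines the past of $U_+$. Theorem 2(2) is new for general data when $a<0$, and also when $a=0$ and $s_c>\frac12$. We do not treat the endpoint $a=-(d-2)^2/4$, where the energy space is not $H^1$, or the threshold case with $a=0$.

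The main new ingredient is the weight constructed in §3.2–3.3. The idea of letting a virial weight depend monotonically on $|u|^2$ is from [Y].

## 2. Preliminaries

Write $S(t)=e^{-it\mathcal L}$, $F(u)=|u|^pu$, $\delta(f)=|K(f)-K(Q)|$ and $P=K-\frac{dp}{2r}N$. Along a solution, $\delta(t)$ means $\delta(u(t))$. The uncentered maximal operator is denoted by $\mathcal M$.

### 2.1 Results used

**(F1)** [MSZ] For $a<0$ there is $m_a>2^*$ such that $\|S(t)f\|_m\le C|t|^{-d(1/2-1/m)}\|f\|_{m'}$ for $2\le m<m_a$. Hence Strichartz estimates hold for the pairs $(\infty,2)$ and $(\gamma,r)$, where $2/\gamma=dp/(2r)<1$.

**(F2)** [OSY] Equation (1.1) has a maximal solution in $C_tH^1$, unique among weak solutions locally bounded in $H^1$. It conserves $M$ and $E$, and its $H^1$ norm blows up at a finite endpoint of the lifespan.

We use three standard consequences for solutions bounded in $H^1$.

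- They are Lipschitz into $H^{-1}$, hence uniformly Hölder into $L^r$. Since $K=2E+2N/r$, the function $\delta(t)$ is uniformly Hölder.
- By Strichartz estimates, they depend on their data in an $L^2$-Lipschitz way on bounded time intervals.
- *Weak limits.* Let $u_n$ be uniformly bounded solutions, with $x_n=0$ or $|x_n|\to\infty$. By Arzelà–Ascoli, a subsequence of $u_n(t,\cdot+x_n)$ converges in $C_{\rm loc}L^2_{\rm loc}$, and weakly in $H^1$ for each $t$. The limit solves (1.1), with $a=0$ in the second case. The same holds for the linear equation.

**(F3)** [MNN; YZZ, Theorem 1.1] $Q$ optimizes $N\le C_{GN}M^{(4-p(d-2))/4}K^{dp/4}$. For $a<0$, all optimizers have the form $cQ(\lambda x)$. Also $P(Q)=0$, and $Q,\nabla Q$ decay exponentially. Consequently,
$$P(f)=\tfrac{dp}2\big(E(f)-E(Q)\big)-\big(\tfrac{dp}4-1\big)\big(K(f)-K(Q)\big),\tag{2.1}$$
$$P(f)\ge K(f)\Big(1-\big(K(f)/K(Q)\big)^{dp/4-1}\Big)\quad\text{if }M(f)\le M(Q).\tag{2.2}$$
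These facts give Theorem 1(2). They also show that the sign of $K(u(t))-K(Q)$ is constant in both theorems, and that $\inf_t\delta(t)>0$ in Theorem 2.

The next two facts are proved in [YZZ] for all parameters in (1.2) with $a<0$. The additional restrictions in that paper are not used for them.

**(F4)** [YZZ, Lemma 5.3] There is $\delta_0>0$ such that every $f\in\Sigma$ with $\delta(f)\le\delta_0$ has the form $e^{i\theta}(Q+v)$ with $\|v\|_{H^1}\le C\delta(f)$.

**(F5)** [YZZ, Proposition 4.1; LZ] The real-linear operator $\mathcal A=-i(\mathcal L+1-F'(Q))$ generates a group on $H^1$. There is an invariant splitting $H^1=\mathbb RV^+\oplus\mathbb RV^-\oplus E^c$, with $\mathcal AV^\pm=\pm e_0V^\pm$, $e_0>0$, and $\|e^{t\mathcal A}|_{E^c}\|\le C(1+|t|)$. The space $E^c$ is the complement of $V^\pm$ with respect to $\Omega(f,g)=\operatorname{Im}\int f\bar g$.

**(F6)** [FXC, AN] Theorem 2(1) holds for $a=0$.

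### 2.2 The virial identity

A *weight* is a smooth real function $\phi$ that equals $|x|^2/2$ near $0$ and has bounded derivatives of every positive order. Set
$$Z_\phi(f)=\operatorname{Im}\int\bar f\,\nabla\phi\cdot\nabla f,$$
$$W_\phi(f)=\int D^2\phi\,\nabla f\cdot\nabla\bar f+\Big(a\frac{x\cdot\nabla\phi}{|x|^4}-\frac{\Delta^2\phi}4\Big)|f|^2-\frac p{2r}\Delta\phi\,|f|^r.$$
Every $H^1$ solution satisfies
$$\tfrac d{dt}Z_\phi(u)=2W_\phi(u).\tag{2.3}$$

Here is the standard justification at this regularity. Let $G_s$ be the unitary group generated by $\nabla\phi\cdot\nabla+\frac12\Delta\phi$. By Hardy's inequality, $K(G_s\,\cdot)$ is differentiable in $s$ as a bounded form on $H^1$. For the nonlinearity $\min(|u|,n)^pu\in L^2$, differentiate $s^{-1}\operatorname{Im}\int\bar u\,G_su$ in $t$ and let $s\to0$. Then let $n\to\infty$. On short intervals the approximate solutions are bounded in $H^1$ and converge in $L^2$ by Strichartz estimates. They therefore converge in $H^1$ by energy conservation.

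Fix a radial weight $\Phi$ with $\Phi=|x|^2/2$ on $|x|\le4$ and $0\le D^2\Phi\le I$. Put $\Phi_R=R^2\Phi(\cdot/R)$. If $|\nabla\phi|\le2|x|$ and $f$ is as in (F4), the decay of $Q$ gives
$$|Z_\phi(f)|\le C\delta(f)+C\|\nabla\phi\|_\infty\delta(f)^2.\tag{2.4}$$

The next lemma follows the method of [DM].

**Lemma 2.1.** *Let $a<0$. After decreasing $\delta_0$, the following hold in $\Sigma$.*

1. *If $\delta(f)\le\delta_0$ and $R$ is large, then $|W_{\Phi_R}(f)-P(f)|\le\frac12|P(f)|$.*
2. *If $\delta(t)\le\delta_0$ on $[t_1,t_2]$, then $\int_{t_1}^{t_2}\delta\le C(\delta(t_1)+\delta(t_2))$.*
3. *If $\delta(t)\to0$ as $t\to\infty$, then $\|u(t)-e^{i(t+\theta)}Q\|_{H^1}\le Ce^{-ct}$ for some $\theta$.*

*Proof.* The functional $W_{\Phi_R}-P$ is an integral over $|x|>4R$ with bounded coefficients. It vanishes at $Q$ by (2.3). By (F4) it is $O(e^{-R}\delta+\delta^2)$, whereas $|P|=(\frac{dp}4-1)\delta$. This gives (1). Then (2) follows from (2.3) and (2.4).

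In (3), we obtain $\int_t^\infty\delta\le C\delta(t)$ for large $t$. Thus the integral decays exponentially, and by Hölder continuity so does $\delta$. Finally,
$$\frac d{dt}\int e^{-it}uQ=i\int e^{-it}uQ\,(|u|^p-Q^p)=O(\delta),$$
so the phase of $e^{-it}u$ in (F4) converges exponentially. ∎

## 3. Weights adapted to the density

Let $k_*=d$ if $p\le\frac4{d-1}$, and $k_*=d-1$ otherwise. In both cases $k_*p>4$.

**Proposition 3.1.** *For each $\eta\in(0,1)$ there is $C_\eta\ge1/\eta$ with the following property. Let $R\ge C_\eta$, and let $\mathcal B\subset\{M=M(Q)\}$ be bounded in $H^1$. There are weights $\phi_f$, $f\in\mathcal B$, whose derivatives of orders $1$ to $4$ are bounded uniformly in $f$, such that:*

**(a)** *$\phi_f=|x|^2/2$ on $|x|\le R$, $\ -\eta I\le D^2\phi_f\le(1+\eta)I$, and $|\nabla\phi_f|\le C_\eta R$.*

**(b)** *If $|f|^2-|g|^2=-\operatorname{div}G$ with $G\in L^1$, then $\int(\nabla\phi_f-\nabla\phi_g)\cdot G\le0$.*

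**(c)** *$\big|\int\Delta^2\phi_f\,|f|^2\big|\le\eta\|f\|_{H^1}\|f\|_{H^1(|x|>R)}$.*

**(d)** *$\int_{\{\Delta\phi_f<k_*-\eta\}}|f|^r\le\eta\|f\|_{H^1}^2$.*

**(e)** *If $\|f\|_{H^1}\le1/\eta$, then $\int_{\{\Delta\phi_f<d-\eta\}}|f|^r\le\eta$.*

It is essential that $C_\eta$ does not depend on $\mathcal B$.

### 3.1 The case $p\le4/(d-1)$

We use the construction of [Y, LY], modified so that the weight is quadratic near the singularity.

Fix a coordinate $x_i$, and let $\mu(s)=\int_{x_i=s}|f|^2$. Let $\omega\ge0$ be an even mollifier of small radius, at most $1$. Put
$$\rho_0=\omega*\big(\mu+\mu(-\,\cdot)\big),\qquad \rho=\rho_0+R^{-1}e^{5-s^2/R^2},\qquad Y(s)=\int_0^s\rho.$$
Then $\int\rho\le C$, $\|(\sqrt\rho)'\|_2\le C\|f\|_{H^1}$, and $\rho>1/R$ on $[-2R,2R]$.

The function
$$m(s)=\sup_{L\in\mathbb R}\,2\int_0^1(1-t)\rho(s+Lt)\,dt$$
is Lipschitz, dominates $\rho$, and vanishes at infinity. We claim that
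$$|m'|\le4\sqrt m\,\mathcal M\big((\sqrt\rho)'\big)\quad\text{a.e.}\tag{3.1}$$
If the supremum is attained at $L=0$, then $m'=\rho'$. If it is attained at $L\ne0$, differentiation in $L$ shows that $m(s)$ is the mean of $\rho$ between $s$ and $s+L$. Differentiation in $s$ then gives $m'=2(m-\rho)/L$. Now $m-\rho\le2\sqrt m(\sqrt m-\sqrt\rho)$, and $\sqrt m-\sqrt\rho$ is at most the integral of $|(\sqrt\rho)'|$ over that interval. This proves (3.1).

For $\lambda>0$, let $H$ be even with $H''=1-\rho/\lambda$. Let $\bar H$ be its convex envelope, and set $A=H-\bar H\ge0$. By Taylor's formula, $\{A=0\}=\{m\le\lambda\}$. Thus $A$ has compact support, $\bar H\in C^{1,1}$, and
$$w_\lambda:=\bar H''=(1-\rho/\lambda)1_{\{m\le\lambda\}}\in[0,1].$$
The function $b_\lambda=s-\bar H'=Y/\lambda+A'$ is odd, nondecreasing, and bounded by $C/\lambda$.

Let $b,w$ be the averages of $b_\lambda,w_\lambda$ over $[e^{-\Lambda}/R,1/R]$ with respect to $d\lambda/(\Lambda\lambda)$. Doing this for each coordinate, define
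$$\phi_f(x)=\sum_i\int_0^{x_i}\omega*b^{(i)}.$$
Since $b'=1-w$ and $w=0$ where $\rho>1/R$, (a) holds once $\Lambda=\Lambda(\eta)$ is fixed.

For (b), mark the objects associated with $g$ by tildes, and put $\bar G(s)=\int_{x_i=s}G_i$. Then $Y-\tilde Y=\omega*(\bar G(-\,\cdot)-\bar G)$. Since $w_\lambda A=\tilde w_\lambda\tilde A=0$, integration by parts gives
$$-\frac2\lambda\int\omega*(b_\lambda-\tilde b_\lambda)\,\bar G=\frac1\lambda\int(b_\lambda-\tilde b_\lambda)(Y-\tilde Y)=\int(b_\lambda-\tilde b_\lambda)^2+\tilde w_\lambda A+w_\lambda\tilde A\ge0.$$
Average in $\lambda$ and sum in $i$.

For (c), the formula for $w_\lambda$ gives $|w'|\le(|\rho'|+|m'|)/(\Lambda m)$. Moreover,
$$\int\partial_i^4\phi_f\,|f|^2=\frac12\int_{|s|>2R}w'\rho_0',\qquad \int_{|s|>2R}\frac{|\rho_0'|^2}m\le C\|\nabla f\|^2_{L^2(|x|>R)}.$$
By (3.1) and the maximal theorem, (c) holds with $\Lambda=C/\eta$.

Finally, the functions $\mu$ are uniformly equicontinuous for $f\in\mathcal B$. If the radius of $\omega$ is small enough, $\partial_i^2\phi_f(x)<1$ therefore implies $\mu(x_i)\le2/R$. The Gagliardo–Nirenberg inequality on hyperplanes gives
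$$\int_{\{\Delta\phi_f<d\}}|f|^{2+4/(d-1)}\le CR^{-2/(d-1)}\|\nabla f\|_2^2.$$
Interpolation with the mass gives (d) and (e) for large $R$. ∎

### 3.2 Building blocks for $p>4/(d-1)$

In this range, small mass on hyperplanes no longer controls the nonlinearity. We instead add small corrections to $\Phi_R$ at many scales. Each correction raises the Hessian where mass concentrates, but only in directions where the Hessian is still below $1$. The corrections are modeled on Brenier's convex potentials [B], although no result from optimal transport is needed.

Let $B$ be the closed unit ball. Fix $\chi\in C_c^\infty(B(0,\frac12))$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,\frac14)$. Let $\kappa$ be the probability density proportional to $e^{-1/(25-|y|^2)}1_{|y|<5}$, and let $\kappa_h=h^{-d}\kappa(\cdot/h)$.

For $0<h<\frac1{20}$, the function $\nu=(\kappa_h*\chi)/\int\chi$ is a probability density on $B$, bounded uniformly in $h$. Let $\Psi$ be the compact set of real $1$-Lipschitz functions $\psi$ on $B$ with $\int\psi\nu=0$.

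For an orthogonal projection $\Pi$ of $\mathbb R^d$ and $\psi\in\Psi$, put
$$g(y)=\max_{w\in B}\big(\Pi y\cdot w-\psi(w)\big),\qquad g_0(y)=\tfrac12|\Pi y|^2+\tfrac12\int|\Pi w|^2\nu(w)\,dw.$$
The *block* with parameters $(\sigma,\Pi,\psi)$, where $\sigma\in\{0,1\}$, is
$$\beta=\sigma\chi\cdot\big(\kappa_h*(g-g_0)+h^4\big).$$

**Lemma 3.2.**

1. *$|\beta|\le C$ and $|D^k\beta|\le C_kh^{1-k}$ for $k\ge1$. Also $D^2\beta=\Theta+O(1)$, where $\Theta=\sigma\chi D^2(\kappa_h*g)$ satisfies $0\le\Theta\le Ch^{-1}\Pi$.*
2. *If $\sigma=1$, then $\int\beta\ge ch^4$.*
3. *Let $0<\xi<1$, $\tau=h^{2-\xi}>2h^2$, $|y_0|\le\frac18$ and $\operatorname{rank}\Pi\ge n$. Either $\operatorname{tr}\Theta(y_0)\ge ch^{-\xi}$, or there is a block $\tilde\beta$ with the same $\Pi$ such that*
$$\tilde\beta\le\beta-c\tau1_{B(y_0,h)}+\big(C\tau h^{n(1-\xi)}+h^4\big)\chi.$$

*Proof.* (1) The function $g$ is convex, $1$-Lipschitz, bounded by $3$ on $B$, and depends only on $\Pi y$.

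(2) Taking $w=y$ in the maximum gives $\int g\nu\ge\int|\Pi y|^2\nu=\int g_0\nu$. Hence $\int\beta\ge h^4\int\chi$.

(3) If $\sigma=0$, we may take $\psi=\frac12|\Pi w|^2-\frac12\int|\Pi w|^2\nu$, for which $g=g_0$ on $B$. Choose $w_0\in\partial g(y_0)$ and let
$$G(y)=g(y)-g(y_0)-w_0\cdot(y-y_0)\ge0.$$

Suppose first that $\sup_{B(y_0,2h)}G>\tau$. Then $\sigma=1$, because $\tau>2h^2$. Convexity gives $(y-y_0)\cdot\nabla G\ge G$ and the sub-mean value inequality. Therefore
$$\operatorname{tr}\Theta(y_0)=-\int\nabla\kappa_h(y-y_0)\cdot\nabla G\ge ch^{-d-2}\int_{B(y_0,4h)}G\ge ch^{-2}\tau.$$

Suppose instead that $G\le\tau$ on $B(y_0,2h)$. Define the $1$-Lipschitz function
$$\hat\psi(w)=\sup_{y\in B}\big(\Pi y\cdot w-g(y)+\tau1_{B(y_0,h)}(y)\big).$$
By the definition of $g$, we have $\hat\psi\le\psi+\tau$.

If $|\Pi w-w_0|\ge2\tau/h$, then in fact $\hat\psi(w)\le\psi(w)$. To see this, take $y\in B(y_0,h)$ and move it a distance $h$ in the direction $\Pi w-w_0$, to a point $y'$. Then
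$$\psi(w)\ge\Pi y'\cdot w-g(y')\ge\Pi y\cdot w-g(y)+2\tau-G(y')\ge\Pi y\cdot w-g(y)+\tau.$$
It follows that $\int\hat\psi\nu\le C\tau(\tau/h)^n$. The function $\tilde g$ associated with $\hat\psi-\int\hat\psi\nu\in\Psi$ thus satisfies
$$\tilde g\le g-\tau1_{B(y_0,h)}+C\tau(\tau/h)^n\quad\text{on }B.$$
Let $\tilde\beta$ be its block with $\sigma=1$. The claim follows because $\chi=1$ and $\kappa_h*1_{B(y_0,h)}\ge c$ on $B(y_0,h)$. ∎

### 3.3 Proof of Proposition 3.1 for $p>4/(d-1)$

We choose a large integer $j_0=j_0(\eta)$, then $C_\eta$, and finally a large integer $J=J(\eta,R,\mathcal B)$. In this subsection, $o(1)$ refers to $j_0\to\infty$ and is uniform in $R,J,f$. For $j\ge j_0$, set
$$h_j=j^{-1/20},\qquad \varepsilon_j=\frac1{j\log^2j},\qquad \ell_{j_0}=\varepsilon_{j_0}R,\qquad \ell_{j+1}=h_j\ell_j.$$
Let $\mathcal Z_j$ be the set of points $z\in\frac{\ell_j}{8\sqrt d}\mathbb Z^d$ with $|z|\ge2R$.

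**Step 1: definition of the weight, and (b).** A *configuration* assigns block parameters, with $h=h_j$, to every pair $(j,z)$ with $j_0\le j\le J$ and $z\in\mathcal Z_j$. Put
$$\phi_j(x)=\varepsilon_j\ell_j^2\sum_{z\in\mathcal Z_j}\beta_{j,z}\Big(\frac{x-z}{\ell_j}\Big),\qquad \phi_{\le j}=\Phi_R+\sum_{j_0\le i\le j}\phi_i,\qquad\phi=\phi_{\le J}.$$
At each level the supports have bounded overlap.

Write $A_{j,z}=D^2\phi_{\le j-3}(z)$. A configuration is *admissible* if, for every $(j,z)$,
$$\Pi_{j,z}\text{ commutes with }A_{j,z},\quad A_{j,z}\le I\text{ on }\operatorname{ran}\Pi_{j,z},\quad A_{j,z}\ge I\text{ on }\ker\Pi_{j,z}.\tag{3.2}$$
Admissible configurations exist, by choosing spectral projections recursively. They form a closed subset of a countable product of compact metric spaces. The functional $\int(\phi-\Phi_R)|f|^2$ is continuous on this set, by dominated convergence. Let $\phi_f$ be the weight of a minimizing configuration.

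Minimality gives $\int(\phi_f-\phi_g)(|f|^2-|g|^2)\le0$. Since $\phi_f-\phi_g$ and its gradient are bounded, this is (b). Since $J$ is finite, the derivatives of $\phi_f$ are bounded uniformly in $f$. From now on, $\phi=\phi_f$.

**Step 2: proof of (a).** Only the Hessian bounds need proof. By Lemma 3.2(1),
$$D^2\phi_j(x)=\varepsilon_j\sum_z\Theta_{j,z}\Big(\frac{x-z}{\ell_j}\Big)+O(\varepsilon_j).\tag{3.3}$$
Since $\sum_{j\ge j_0}\varepsilon_j=o(1)$, for every $j$ we have
$$D^2\phi_{\le j}\ge D^2\Phi_R-o(1)I,\qquad D^2\phi\ge D^2\phi_{\le j}-o(1)I.\tag{3.4}$$
This gives the lower bound. Next,
$$|D^2\phi_{\le j}(x)-A_{j,z}|\le C\varepsilon_j/h_j\quad\text{if }|x-z|\le\ell_j.\tag{3.5}$$
Indeed, the last three levels contribute $O(\varepsilon_j/h_j)$, while
$$\ell_j|D^3\phi_{\le j-3}|\le C\ell_j/R+C\ell_j\sum_{i\le j-3}\varepsilon_ih_i^{-2}\ell_i^{-1}\le C\varepsilon_j.$$

Fix $x$. Let $\lambda_j$ be the largest eigenvalue of $D^2\phi_{\le j}(x)$, with unit eigenvector $e$. Suppose that $\lambda_j\ge1+\eta/2$. For $|x-z|\le\ell_j$, (3.5) gives $(\lambda_j-A_{j,z})e=O(\varepsilon_j/h_j)$. Applying $\Pi_{j,z}$ and using (3.2), we get $|\Pi_{j,z}e|\le C\eta^{-1}\varepsilon_j/h_j$. By (3.3),
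$$\lambda_j\le\lambda_{j-1}+C\varepsilon_j+C\eta^{-2}(\varepsilon_j/h_j)^3.$$
These increments sum to $o(1)$, and $\lambda_{j_0-1}\le1$. Hence $\lambda_J\le1+\eta$.

**Step 3: local minimality.** We claim that every block $\tilde\beta$ with projection $\Pi_{j,z}$ satisfies
$$\int(\beta_{j,z}-\tilde\beta)\Big(\frac{x-z}{\ell_j}\Big)|f|^2\,dx\le Ch_j^6\int_{B(z,3\ell_j/4)}|f|^2.\tag{3.6}$$
Replace $\beta_{j,z}$ by $\tilde\beta$. Condition (3.2) still holds through level $j+2$. Now go through the levels $i=j+3,\dots,J$ in order. Wherever (3.2) fails, replace the block by a zero block with a projection satisfying (3.2). The result is admissible.

A failure can occur only at a center lying in the support of an earlier change. Thus all changes are supported within distance $\frac12\sum_{i\ge j}\ell_i<\frac34\ell_j$ of $z$. The changes at levels $i\ge j+3$ have total size at most
$$C\sum_{i\ge j+3}\varepsilon_i\ell_i^2\le C\varepsilon_j\ell_j^2h_j^6.$$
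Minimality now gives (3.6).

**Step 4: proof of (c).** Suppose that $\sigma_{j,z}=1$. Let $f_{B'}$ be the mean of $f$ over $B'=B(z,\ell_j)\subset\{|x|>R\}$. Let $X^2$ and $Y^2$ be the means of $|f|^2$ and $|f-f_{B'}|^2$ over $B'$.

Apply (3.6) with $\tilde\beta=0$. By Lemma 3.2(2) and $|f_{B'}|^2=X^2-Y^2$,
$$ch_j^4(X^2-Y^2)-CXY\le Ch_j^6X^2.$$
Since $Y\le X$, this gives $X\le Ch_j^{-4}Y$.

Put $s=\frac{2d}{d+2}<2$ and $\mathcal N=\big(\mathcal M(1_{|x|>R}|\nabla f|^s)\big)^{1/s}$. Then $\|\mathcal N\|_2\le C\|\nabla f\|_{L^2(|x|>R)}$. For almost every $x\in B'$, the Sobolev–Poincaré and pointwise Poincaré inequalities give $Y+|f(x)-f_{B'}|\le C\ell_j\mathcal N(x)$. Hence
$$|f(x)|\le Ch_j^{-4}\ell_j\,\mathcal N(x).$$

For a given $x$, use this at the last level $j$ having a nonzero block whose support contains $x$. The bounds $|\Delta^2\phi_i|\le C\varepsilon_ih_i^{-3}\ell_i^{-2}$ grow at least geometrically in $i$. Therefore
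$$|\Delta^2(\phi-\Phi_R)(x)|\,|f(x)|^2\le C\varepsilon_jh_j^{-11}\mathcal N(x)^2=o(1)\,\mathcal N(x)^2.$$
Together with $|\Delta^2\Phi_R|\le CR^{-2}1_{|x|>R}$, this proves (c).

**Step 5: a Morrey bound where $\Delta\phi$ is small.** Let $(n,\alpha)$ be either $(2,2s_c)$ or $(1,\frac12)$, so that $\alpha<n$. Put $S_n=\{\Delta\phi<d-n+1-\eta\}$. We claim that
$$\int_{B(x,s)}|f|^2\le C(\eta)\,(s/R)^\alpha\qquad(x\in S_n,\ s\ge\ell_J),\tag{3.7}$$
with $C(\eta)$ independent of $R,J,f$.

Fix $x\in S_n$. By (3.4), $|x|>3R$. For each $j$, choose $z\in\mathcal Z_j$ with $|x-z|\le\ell_j/8$. Then $\operatorname{rank}\Pi_{j,z}\ge n$. Otherwise $A_{j,z}$ would have at least $d-n+1$ eigenvalues $\ge1$, and (3.4)–(3.5) would give $\Delta\phi(x)\ge d-n+1-o(1)$.

Choose $\alpha_1$ and $\xi>0$ with $\alpha<\alpha_1<n(1-\xi)$. Set $m_j=\int_{B(x,\ell_j)}|f|^2$, and call $j$ *heavy* if $m_{j+1}>h_j^{\alpha_1}m_j$.

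At a heavy level, apply Lemma 3.2(3) with $y_0=(x-z)/\ell_j$. Since $B(z,3\ell_j/4)\subset B(x,\ell_j)$, its second alternative and (3.6) would give
$$c\,h_j^{2-\xi+\alpha_1}\le Ch_j^{2-\xi+n(1-\xi)}+Ch_j^4.$$
This is false for large $j_0$. So the first alternative holds at every heavy level.

Since $\Delta\phi(x)<d$, (3.3) implies
$$\sum_{j\text{ heavy}}\varepsilon_jh_j^{-\xi}\le C.$$
The summands decrease in $j$. Hence, for $i\le J$, there are at most $Ci^{1-\xi/20}\log^2i$ heavy levels below $i$. Use $m_{j+1}\le m_j$ at heavy levels and $m_{j+1}\le h_j^{\alpha_1}m_j$ at the others. This yields
$$m_i\le M(Q)\,(\ell_i/\ell_{j_0})^{\alpha_1}\exp\big(Ci^{1-\xi/20}\log^3i\big).$$
Since $\ell_i/\ell_{j_0}\le2^{j_0-i}$ and $\alpha_1>\alpha$, we get $m_i\le C(\eta)(\ell_{i+1}/R)^\alpha$. This proves (3.7) for $s\le\ell_{j_0}$. For larger $s$ it follows from the mass bound.

**Step 6: proof of (d) and (e).** We use Hedberg's argument [H]. Let $q=4/(d-\alpha)$. By (3.7) and the pointwise Poincaré inequality, for almost every $x\in S_n$,
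$$|f(x)|\le Cs\,\mathcal M(\nabla f)(x)+\vartheta s^{-2/q}\qquad(s\ge\ell_J),$$
where $\vartheta=C(\eta)R^{-\alpha/2}$.

If $0<|f(x)|\le2\vartheta\ell_J^{-2/q}$, choose $s=(2\vartheta/|f(x)|)^{q/2}$. This gives
$$|f(x)|^{2+q}\le C\vartheta^q\mathcal M(\nabla f)(x)^2.$$
Since $2+q<2^*$, the integral of $|f|^{2+q}$ over $\{|f|>2\vartheta\ell_J^{-2/q}\}$ tends to zero as $J\to\infty$, uniformly on $\mathcal B$. For large $J$ we therefore have
$$\int_{S_n}|f|^{2+q}\le C(\eta)R^{-\alpha q/2}\|f\|_{H^1}^2.$$
For $n=2$ we have $q=p$, which gives (d) for large $R$. For $n=1$ we have $q<p$, and interpolation with $L^{2^*}$ gives (e). ∎

## 4. Solutions with $K>K(Q)$

In this section, $u$ is as in Theorem 1(3) or Theorem 2(2).

**Lemma 4.1.** *There are $\eta,c>0$, independent of $R\ge C_\eta$ and $\mathcal B$, such that*
$$W_{\phi_f}(f)\le-c\,\delta(f)$$
*whenever $f\in\mathcal B$, $E(f)=E(u)$ and $K(f)\ge K(Q)+1/R$.*

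*Proof.* By (a), $|\nabla\phi_f|\le2|x|$. Thus the potential coefficient in $W_{\phi_f}$ differs from $a|x|^{-2}$ by $O(R^{-2})1_{|x|>R}$. By (a) and (c),
$$W_{\phi_f}(f)\le K(f)-\frac p{2r}\int\Delta\phi_f\,|f|^r+C\eta\|f\|_{H^1}\|f\|_{H^1(|x|>R)}.\tag{4.1}$$
We distinguish three regimes.

*Large kinetic energy.* By (d) and $N/r=K/2-E$, the right side of (4.1) is at most
$$K-\tfrac{k_*p}4(K-2E)+C\eta K.$$
Since $k_*p>4$, this is at most $-cK$ for small $\eta$ and $K\ge K_1$, where $K_1$ is fixed.

*Bounded kinetic energy, away from $Q$.* For $K\le K_1$ and small $\eta$, (e) and (2.1) give
$$W_{\phi_f}(f)\le P(f)+C\eta\le-\big(\tfrac{dp}4-1\big)\delta(f)+C\eta.$$
This suffices when $\delta(f)\ge\delta_1$, for any fixed $\delta_1>0$ and $\eta\ll\delta_1$. It finishes the case $E(u)<E(Q)$.

*Near $Q$.* Let $f\in\Sigma$ and $1/R\le\delta(f)\le\delta_1\le\delta_0$. By (F4) and the decay of $Q$, the $H^1$ and $L^r$ norms of $f$ on $|x|>R$ are $O(\delta(f))$. Thus (4.1) gives
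$$W_{\phi_f}(f)\le P(f)+C\eta\,\delta(f)+C\delta(f)^r.$$
Choose first $\delta_1$ and then $\eta$ small. ∎

**Lemma 4.2.** *Suppose that $\delta(t)\ge1/R$ on $[t_1,t_2]$, where $R\ge C_\eta$. Take $\mathcal B=u([t_1,t_2])$ and put $z(t)=Z_{\phi_{u(t)}}(u(t))$. Then*
$$2c\int_{t_1}^{t_2}\delta\le z(t_1)-z(t_2).$$

*Proof.* Partition the interval by points $s_n$ with equal spacing $\tau$. Write $\phi^n=\phi_{u(s_n)}$ and $w_n=W_{\phi^n}(u(s_n))$. The continuity equation $\partial_t|u|^2=-2\operatorname{div}\operatorname{Im}(\bar u\nabla u)$ and (b) give
$$\int_{s_{n-1}}^{s_n}Z_{\phi^n}(u)\,dt\le\int_{s_{n-1}}^{s_n}Z_{\phi^{n-1}}(u)\,dt.$$
By (2.3), the left side is $\tau z(s_n)-\tau^2w_n+o(\tau^2)$. The right side is $\tau z(s_{n-1})+\tau^2w_{n-1}+o(\tau^2)$. The errors are uniform, because the derivatives of the weights are uniformly bounded and $u\in C([t_1,t_2];H^1)$. Hence
$$z(s_n)-z(s_{n-1})\le\tau(w_n+w_{n-1})+o(\tau).$$
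Apply Lemma 4.1, sum in $n$, and let $\tau\to0$. ∎

**Proposition 4.3.** *If $u$ is global forward in time, then $E(u)=E(Q)$ and $\delta(t)\to0$ as $t\to\infty$. Moreover, $u$ is not global in both directions.*

*Proof.* Suppose that $\delta\ge1/R$ on $[t_1,\infty)$ for some $R\ge C_\eta$. By (a), $|z(t)|\le C\sqrt{\delta(t)}$, with $C$ depending on $R$ but not on $\mathcal B$. By Lemma 4.2, $y(t)=\int_{t_1}^t\delta$ satisfies $y\le C(1+\sqrt{y'})$. Since $y\to\infty$, eventually $y'\ge cy^2$. This is impossible on a half-line. Hence $\liminf_{t\to\infty}\delta(t)=0$, and so $E(u)=E(Q)$.

Now consider any interval $[t_1,t_2]$ on which $\delta\ge1/R$, with equality at both ends. Lemma 4.2, (a) and (2.4) give
$$\int_{t_1}^{t_2}\delta\le C/R,$$
with $C$ independent of $R$. The function $\delta$ is uniformly Hölder as long as $\delta\le1$. Thus $\max_{[t_1,t_2]}\delta\to0$ as $R\to\infty$, uniformly over such intervals. Together with $\liminf\delta=0$, this proves $\delta(t)\to0$.

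If $u$ were global in both directions, then $t=0$ would lie in such an interval for every large $R$. This would force $\delta(0)=0$, a contradiction. ∎

## 5. Solutions with $K<K(Q)$

Let $a<0$, and let $u$ be as in Theorem 1(1) or Theorem 2(1). Then $u$ is global and bounded in $H^1$. We adapt the approach of Tao [T] and Dodson–Murphy [DoM], using (F6) in place of radial symmetry. No Strichartz estimate for derivatives is needed, which is why no restriction on $(d,p,a)$ appears.

**Proposition 5.1.** *If $u$ does not scatter forward, then $E(u)=E(Q)$ and $\delta(t)\to0$ as $t\to\infty$. Moreover, $u$ scatters in at least one direction.*

*Proof.* Choose $m\in(2^*,m_a)$ so close to $2^*$ that $2<(p+1)m'<2^*$. Then $F(u)$ is bounded in $L^{m'}$, and the decay in (F1) is integrable at infinity. For $t>T\ge0$, the function
$$S(t-T)u(T)-S(t)u(0)=i\int_0^TS(t-s)F(u(s))\,ds$$
is therefore $O((t-T)^{-c})$ in $L^m$. It is also bounded in $L^2$. By interpolation,
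$$\|S(t-T)u(T)\|_r\le\|S(t)u(0)\|_r+C(t-T)^{-c}.\tag{5.1}$$
By (F1) and density, $\|S(t)f\|_r\to0$ as $t\to\infty$ for every $f\in H^1$.

**Step 1: if $\|u(t_n)\|_r\to0$ for some $t_n\to\infty$, then $u$ scatters forward.**

For each fixed $l$, we have $\sup_{|s|\le l}\|u(t_n+s)\|_r\to0$. Otherwise Lions' vanishing lemma would produce a nonzero weak limit of translates $u(t_n+\cdot,x_n+\cdot)$. This limit would vanish at time $0$, contradicting uniqueness.

Apply (5.1) with $T=t_n-l$, and use Duhamel's formula and (F1) on $[t_n-l,t_n]$. Letting $n\to\infty$ and then $l\to\infty$ gives
$$\sup_{t\ge t_n}\|S(t-t_n)u(t_n)\|_r\to0.$$

Let $q=p/(1-2/\gamma)$. Since $dp>4$, we have $q>\max(\gamma,p+1)$. Interpolation with the Strichartz estimate shows that $S(t-t_n)u(t_n)\to0$ in $L^q([t_n,\infty);L^r)$. By (F1) and Hardy–Littlewood–Sobolev, the Duhamel term has $L^qL^r$ norm at most $C\|u\|_{L^qL^r}^{p+1}$. A continuity argument gives $u\in L^q([0,\infty);L^r)$.

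Hölder's inequality gives
$$\|F(u)-F(v)\|_{L^{\gamma'}L^{r'}}\le C\big(\|u\|_{L^qL^r}+\|v\|_{L^qL^r}\big)^p\|u-v\|_{L^\gamma L^r}.\tag{5.2}$$
Hence $u\in L^\gamma L^r$, and $S(-t)u(t)$ converges to some $u_+$ in $L^2$ and weakly in $H^1$. It follows that $N(u(t))\to0$ and
$$K(S(-t)u(t))\to2E(u)\ge K(u_+).$$
For convergence in $H^1$, it remains to prove the reverse inequality.

Let $u_n$ be the solution with $u_n(n)=S(n)u_+$. It has mass $M(Q)$ and energy at most $K(u_+)/2\le E(Q)$. Also $K(u_+)\le2E(Q)<K(Q)$. So the $u_n$ are global and uniformly bounded in $H^1$.

For a large fixed $T$, the same continuity argument shows that $u_n$ is small in $L^q([T,n];L^r)$. By (5.2),
$$\|u_n(T)-u(T)\|_2\le C\|u_n(n)-u(n)\|_2\to0.$$
Thus $u_n(T)\to u(T)$ in $L^r$ and weakly in $H^1$. Hence $2E(u)\le\liminf2E(u_n)\le K(u_+)$, as required.

**Step 2: $\sup_{t\ge0}\|u(t)\|_{L^r(|x|>R)}\to0$ as $R\to\infty$.**

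Otherwise there are $t_n\to\infty$ and $|x_n|\to\infty$ such that $u(t_n+\cdot,x_n+\cdot)$ has a nonzero weak limit $w$. This limit solves (1.1) with $a=0$.

Write $u(t_n)=w(0,\cdot-x_n)+f_n$. By weak convergence, Hardy's inequality and the Brezis–Lieb lemma, $M$, $K$ and $N$ decouple asymptotically. The inverse-square term of the translated profile tends to zero. For large $n$, (2.2) gives $P(f_n)\ge0$, and hence $E(f_n)\ge0$. Writing $E_0$ for the energy with $a=0$, we conclude that
$$M(w)\le M(Q),\qquad\|\nabla w(0)\|_2^2\le K(Q),\qquad E_0(w)\le E(Q).$$

By (F3), $M(Q)^{(1-s_c)/s_c}K(Q)$ is a fixed multiple of a negative power of $C_{GN}$. The ratio $E(Q)/K(Q)$ does not depend on $a$. The constant $C_{GN}$ is strictly larger for $a<0$ than for $a=0$, as one sees by testing with the free ground state. So $w$ lies strictly below the free threshold.

By (F6) and scaling, $e^{il\Delta}w(-l)\to w_-$ in $H^1$ as $l\to\infty$. On the other hand, $e^{il\Delta}w(-l)$ is the weak limit of $[S(l)u(t_n-l)](\cdot+x_n)$. By (5.1), its $L^r$ norm is at most $Cl^{-c}$. Thus $w_-=0$, and mass conservation gives $w=0$, a contradiction.

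**Step 3: the virial estimate.**

Suppose that $u$ does not scatter forward. By Step 1, $\inf_{t\ge0}\|u(t)\|_r>0$. We claim that for large $R$,
$$W_{\Phi_R}(u(t))\ge c\,\delta(t)\qquad(t\ge0).\tag{5.3}$$
If $u(t)\in\Sigma$ and $\delta(t)\le\delta_0$, this is Lemma 2.1(1). In all other cases, $\delta(t)\ge\delta_1$ for a fixed $\delta_1>0$.

Let $\chi_R=\chi(\cdot/4R)$, with $\chi$ as in §3.2. Since $0\le D^2\Phi_R\le I$, Step 2 gives
$$W_{\Phi_R}(u)\ge K(\chi_Ru)-\tfrac{dp}{2r}N(u)-CR^{-2}\ge P(\chi_Ru)-o(1)$$
as $R\to\infty$, uniformly in $t\ge0$. For large $R$, we also have
$$c\le K(\chi_Ru)\le K(u)+CR^{-2}\le K(Q)-\delta_1/2.$$
So $P(\chi_Ru)\ge c$ by (2.2), which proves (5.3).

Since $Z_{\Phi_R}(u)$ is bounded, (2.3) gives $\int_0^\infty\delta<\infty$. Uniform continuity then gives $\delta(t)\to0$, and hence $E(u)=E(Q)$.

If $u$ scattered in neither direction, (5.3) would hold on all of $\mathbb R$. By (2.4), $Z_{\Phi_R}(u(t))$ would tend to $0$ at both ends. Then $\delta\equiv0$, a contradiction. ∎

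## 6. The special solutions

Throughout this section, $a<0$.

**Proposition 6.1.** *For each sign there is a solution $U_\pm$ in $\Sigma$ with $\pm(K(U_\pm)-K(Q))>0$ and $\|U_\pm(t)-e^{it}Q\|_{H^1}\le Ce^{-ct}$ for $t\ge0$.*

*Proof.* For $\lambda\ne1$, the function $Q^\lambda=\lambda^{d/2}Q(\lambda x)$ has energy less than $E(Q)$. Choose $\mu$ so that $f_\lambda=e^{i\mu|x|^2}Q^\lambda\in\Sigma$. Then
$$K(f_\lambda)-K(Q)=\tfrac2r(\lambda^{dp/2}-1)N(Q).$$
Let $\lambda\to1$ from the side that gives the desired sign.

The solution with data $f_\lambda$ must reach $\delta=\delta_0$. Otherwise it would be global, and Lemma 2.1(2) would give first $\delta\in L^1(\mathbb R)$ and then $\delta\equiv0$.

After applying symmetries, we obtain solutions $u_n$ in $\Sigma$ and times $T_n>0$ with
$$K(u_n(0))=K(Q)\pm\delta_0,\qquad \delta(u_n)\le\delta_0\text{ on }[0,T_n],\qquad\delta(u_n(T_n))\to0.$$
By (F4) and $L^2$-Lipschitz dependence, $T_n\to\infty$. By Lemma 2.1(2), $\int_0^{T_n}\delta(u_n)\le C$.

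Let $u$ be a weak limit of $u_n$ on $[0,\infty)$. By (F4), the $H^1$ distance from $u(t)$ to $\{e^{i\theta}Q\}$ is at most $C\liminf_n\delta(u_n(t))$. This is integrable in $t$ by Fatou's lemma. The conservation laws therefore force $u(t)\in\Sigma$.

Since no mass is lost, $u_n(t)\to u(t)$ in $L^2$, and hence in $L^r$. Thus $K(u_n(t))\to K(u(t))$. We obtain $K(u(0))=K(Q)\pm\delta_0$ and $\int_0^\infty\delta(u)<\infty$, so $\delta(u(t))\to0$. Apply Lemma 2.1(3) and rotate the phase. ∎

**Proposition 6.2.** *Suppose that $\|u(t)-e^{it}Q\|_{H^1}$ decays exponentially and $u\ne e^{it}Q$. Then $u(t)=e^{-iT}U_\pm(t+T)$ for a unique sign and a unique $T$.*

*Proof.* We first transfer (F5) to $L^2$. The operator $F'(Q)$ maps $L^r$ boundedly into $L^{r'}$, and $\gamma>2$. Hence $e^{t\mathcal A}$ is a group on $L^2$ and satisfies Strichartz estimates on bounded time intervals.

Let $\pi_c$ be the projection onto $E^c$. The group preserves $\Omega$, so
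$$\Omega(e^{t\mathcal A}\pi_cf,g)=\Omega(f,e^{-t\mathcal A}\pi_cg).$$
By duality, $e^{t\mathcal A}\pi_c$ has norm $O(1+|t|)$ on $H^{-1}$. By interpolation, the same bound holds on $L^2$. If $\pi$ is the projection onto $\mathbb RV^-$, it follows that
$$\|e^{-t\mathcal A}(1-\pi)\|_{L^2\to L^2}\le C(1+t)\qquad(t\ge0).\tag{6.1}$$

The function $v=e^{-it}u-Q$ solves $v_t=\mathcal Av+\mathcal R(v)$, where $\mathcal R(v)=i(F(Q+v)-F(Q)-F'(Q)v)$. On bounded subsets of $L^r$,
$$\|\mathcal R(v)-\mathcal R(\tilde v)\|_{r'}\le C(\|v\|_r+\|\tilde v\|_r)^{\min(p,1)}\|v-\tilde v\|_r.$$
Let $w=v-\tilde v$ be the difference of two exponentially decaying solutions, where $\tilde v=0$ is allowed. For large integers $k$, Strichartz estimates give
$$w(k+1)=e^{\mathcal A}w(k)+g_k,\qquad\|g_k\|_2\le Ce^{-ck}\|w(k)\|_2.$$

Suppose that $\|w(k)\|_2=O(e^{-\lambda k})$ with $\lambda>0$. Summing backward from infinity and using (6.1), we get $(1-\pi)w(k)=O(e^{-(\lambda+c)k})$. The increments of $e^{e_0k}\pi w(k)$ are $O(e^{(e_0-\lambda-c)k})$. If $\lambda+c\le e_0$, we may therefore replace $\lambda$ by $\lambda+c/2$. After finitely many steps,
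$$w(k)=Ae^{-e_0k}V^-+O(e^{-\lambda'k})\quad\text{in }L^2,$$
for some $A\in\mathbb R$ and $\lambda'>e_0$.

If $A=0$, then $w(k)=-\sum_{n\ge k}e^{(k-n-1)\mathcal A}g_n$. Thus $X=\sup_{k\ge k_0}e^{\lambda'k}\|w(k)\|_2$ satisfies $X\le Ce^{-ck_0}X$. Taking $k_0$ large gives $w=0$.

Consequently $u$ is determined by the number $A(u)$ defined by $e^{e_0k}v(k)\to A(u)V^-$. This number vanishes only for the standing wave. Replacing $u(t)$ by $e^{-iT}u(t+T)$ multiplies it by $e^{-e_0T}$. Hence there are at most two nontrivial classes, one for each sign of $A(u)$. The solutions $U_+$ and $U_-$ lie in different classes, because $K-K(Q)$ has opposite signs on them. ∎

## 7. Proof of the theorems

Theorem 2 follows from Propositions 4.3 and 5.1 and time reversal, together with (F6) when $a=0$.

For Theorem 1, Proposition 6.1 provides $U_\pm$. By Proposition 4.3, $U_+$ blows up in finite negative time. The solution $U_-$ does not scatter forward, because its $L^r$ norm does not tend to zero. By Proposition 5.1 it scatters backward.

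Now let $u(0)\in\Sigma$. Case (2) was settled in §2.1. Suppose that $K(u(0))<K(Q)$ and $u$ fails to scatter in some direction, or that $K(u(0))>K(Q)$ and $u$ is global in some direction. After time reversal, that direction is forward. Proposition 5.1 or Proposition 4.3 gives $\delta(t)\to0$. By Lemma 2.1(3) and Proposition 6.2, $u$ equals $U_-$ or $U_+$, respectively, up to symmetries. ∎
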